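\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\mm}{\mathsf m}
\newcommand{\as}{\mathsf a}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tan}{Tan}

\begin{document}

\title[A geometric characterization of Hardy inequalities]{A geometric characterization of weighted Hardy inequalities on arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lehrb\"ack proved that a uniformly thick boundary suffices for the $(p,\beta)$-Hardy inequality in a range of exponents $\beta<p-1$. We give a geometric condition that is both necessary and sufficient, for every open set $\Omega\subsetneq\R^n$, every $1\le p<\infty$ and every $\beta\in\R$. For $\beta<p-1$ it says that no weak tangent $F$ of $\R^n\setminus\Omega$ satisfies $\dim_HF\le n-p+\beta\le\dim_AF$, and it is equivalent to an explicit covering estimate. At the endpoint $\beta=p-1$, a simply connected planar domain admits the inequality if and only if no half-plane is a limit of its rescalings. The proofs rest on a mass transport identity for limits of almost extremal functions.
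\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$. The letters $\Omega,G,D$ denote nonempty proper open subsets of $\R^n$, and $\delta_\Omega(x)=\dist(x,\Omega^c)$. For $1\le p<\infty$ and $\beta\in\R$, we say that $\Omega$ \emph{admits the $(p,\beta)$-Hardy inequality} if there is a constant $C$ with
\begin{equation}\label{H}
\int_\Omega|u|^p\delta_\Omega^{\beta-p}\,dx\le C\int_\Omega|\nabla u|^p\delta_\Omega^{\beta}\,dx
\qquad\text{for all }u\in C_c^\infty(\Omega).
\end{equation}
By mollification one may equally use $\Lip_c(\Omega)$, the Lipschitz functions with compact support in $\Omega$. We write
\[
s=n-p+\beta,
\]
so that $\beta<p-1$ means $s<n-1$. Balls are open, and $B_R=B(0,R)$. The content $\Ha^\lambda_\infty(E)$ is the infimum of $\sum r_i^\lambda$ over covers of $E$ by balls of radii $r_i$. Hausdorff dimension is denoted by $\dim_H$. The Assouad dimension $\dim_AE$ is the infimum of those $t$ for which $E\cap B(w,R)$ can be covered by $C(R/r)^t$ balls of radius $r$, uniformly in $w\in E$ and $0<r<R<\infty$.

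\subsection{Previous results}
Extending work of Ne\v cas \cite{Ne}, Ancona \cite{An}, Lewis \cite{Lew} and Wannebo \cite{W}, Lehrb\"ack \cite[Theorem 1.2]{L14} proved the following. If $p>1$, $0\le\lambda\le n-1$, and
\begin{equation}\label{thick}
\Ha^\lambda_\infty\big(\partial\Omega\cap B(x,2\delta_\Omega(x))\big)\ge c\,\delta_\Omega(x)^\lambda\qquad\text{for all }x\in\Omega,
\end{equation}
then \eqref{H} holds whenever $s<\lambda$. The strongest related results that we know of are these.

\begin{itemize}
\item \emph{Sufficient conditions.} For $s<n-1$, Lehrb\"ack \cite{L17} proved \eqref{H} when $\dim_A\Omega^c<s$, and also when $\Omega=\Omega_0\setminus E$ with $\Omega_0^c$ uniformly thick and $\dim_AE<s$. For $s\ge n-1$ thickness is not enough. In that range Koskela and Lehrb\"ack \cite{KL} require thickness of the part of the boundary that is accessible by John curves; see \cite{AA} for a recent discussion.

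\item \emph{Pointwise inequalities.} For $s<n-1$, uniform thickness characterizes the stronger pointwise Hardy inequality. This was completed by Azzam \cite{Az}, following Koskela, Nandi and Nicolau \cite{KNN}. See \cite{GK,EGKS} for metric spaces.

\item \emph{Necessary conditions.} For $s<n-1$, \eqref{H} forces $\dim_H\Omega^c>s$ or $\dim_A\Omega^c<s$, together with a similar alternative in each ball. This is due to Koskela and Zhong \cite{KZ} for $\beta=0$ and to Lehrb\"ack \cite{L08,L17} in general. These conditions are not sufficient, as $\Omega^c=\mathbb Z^n\cup\overline{B_1}$ shows.

\item \emph{Characterizations.} Inequality \eqref{H} is equivalent to inequalities between capacities \cite{Maz,ILV}. For $s<0$ it holds in every domain \cite{Av}. For $p=n$ and $\beta=0$ it is equivalent to uniform thickness of the complement \cite{An,Lew}.
\end{itemize}
To our knowledge, no geometric characterization among general open sets was known for any $s>0$. This includes the classical case $p=2$, $\beta=0$, $n\ge3$.

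\subsection{New results}
Write $G_k\to G$ if $\delta_{G_k}\to\delta_G$ locally uniformly on $\R^n$. This is local Hausdorff convergence of the complements. By the Arzel\`a--Ascoli theorem,
\[
\K=\{G:\delta_G(0)=1\}
\]
is a compact metrizable space. For $x\in\Omega$ put $\Omega_x=(\Omega-x)/\delta_\Omega(x)\in\K$, and let $\Tan(\Omega)$ be the closure of $\{\Omega_x:x\in\Omega\}$ in $\K$. For $G\in\K$ let $D(G)$ be the component of $G$ that contains $0$.

If $G\in\Tan(\Omega)$, we call $G^c$ a \emph{weak tangent} of $\Omega^c$ and $D(G)$ a \emph{limit domain} of $\Omega$. The scales $\delta_\Omega(x)$ need not tend to $0$, so blow-downs and limits of translates are included.

For $t\in\R$ let $\mu^t_G$ be the measure with density $\delta_G^{t-n}$ on $G$ and $0$ on $G^c$. It gives mass comparable to $\ell^t$ to a Whitney cube of side $\ell$. Define
\begin{align*}
\mm(G)&=\inf\{t:\ \mu_G^t(B)<\infty\text{ for every ball }B\},\\
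\as(G)&=\inf\Big\{t:\ \sup_{w\in G^c,\,R>0}R^{-t}\mu^t_G(B(w,R))<\infty\Big\}.
\end{align*}
These are the Minkowski and Assouad dimensions of the boundary as seen from inside $G$. The second is a one-sided version of Aikawa's dimension \cite{Ai}; compare \cite{W2}.

Both defining conditions persist when $t$ increases, and both hold for $t=n$. Both fail for $t\le0$, as one sees by integrating over a ball in $G$ that touches $\partial G$. Hence $0\le\mm(G)\le\as(G)\le n$.

Call $G$ \emph{wide} if $\limsup_{|y|\to\infty}\delta_G(y)/|y|>0$. The \emph{critical interval} of $G$ is
\[
I(G)=\begin{cases}[\mm(G),\as(G)]&\text{if $G$ is wide},\\ [\mm(G),\infty)&\text{otherwise.}\end{cases}
\]
For example, it is $\{n-1\}$ for a half-space, $[n-1,\infty)$ for a ball, $\{0\}$ for the complement of a point, and $[0,\infty)$ for $\R^n\setminus\mathbb Z^n$.

\begin{thm}\label{A}
Let $1\le p<\infty$ and $\beta\in\R$. An open set $\Omega$ admits the $(p,\beta)$-Hardy inequality if and only if $n-p+\beta\notin I(D)$ for every limit domain $D$ of $\Omega$.
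\end{thm}

In the range of \cite{L14}, the criterion can be stated with classical dimensions. It also has a form that involves no limits.

\begin{thm}\label{B}
Let $1\le p<\infty$, $\beta<p-1$ and $s=n-p+\beta$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Omega$ admits the $(p,\beta)$-Hardy inequality.
\item[(ii)] Every weak tangent $F$ of $\Omega^c$ satisfies $\dim_HF>s$ or $\dim_AF<s$.
\item[(iii)] There is a constant $A$ such that, for every ball $B$ of radius $R$ and every finite family of balls $B(x_i,r_i)$ covering $\Omega^c\cap\overline{2B}$,
\[
\int_{(\Omega\cap B)\setminus\bigcup_iB(x_i,2r_i)}\delta_\Omega^{\beta-p}\,dx\le A\Big(R^s+\sum_ir_i^s\Big).
\]
\end{enumerate}
Under {\rm(iii)}, the constant in \eqref{H} can be chosen to depend only on $n,p,\beta,A$.
\end{thm}

Thus the Koskela--Zhong dichotomy becomes sufficient once it is imposed on all weak tangents. Condition \eqref{thick} implies $\dim_HF\ge\lambda$ for every weak tangent $F$, by \eqref{usc} below. So Theorem \ref{B} contains \cite[Theorem 1.2]{L14}.

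For two large classes of open sets, we also determine exactly when the bound $\beta<p-1$ of Ne\v cas and Lehrb\"ack can be passed.

\begin{thm}\label{C}
Let $1\le p<\infty$. Assume that either
\begin{enumerate}
\item[(A)] there is $c>0$ with $|\Omega^c\cap B(z,r)|\ge cr^n$ for all $z\in\Omega^c$ and $r>0$, or
\item[(B)] $n=2$ and $\Omega$ is a simply connected domain.
\end{enumerate}
Then $\Omega$ admits the $(p,p-1)$-Hardy inequality if and only if no limit domain of $\Omega$ is a half-space. In that case there is $\varepsilon>0$ such that \eqref{H} holds for all $\beta<p-1+\varepsilon$.
\end{thm}

Section \ref{s:app} gives two applications. First, for $\beta<p-1$ the validity of \eqref{H} depends only on $s$ and on the bi-Lipschitz class of $\Omega^c$ as a metric space. Second, we give an explicit sufficient condition for complements made of infinitely many thick pieces of unrelated sizes.

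We work only in $\R^n$ and do not treat the metric space versions in \cite{L14,L17}. The sufficiency proofs use compactness and give no explicit constants.

\subsection{Method}
The main task is to produce a critical limit domain when \eqref{H} fails. An arbitrary limit need not be critical. We therefore choose the base point at random, with density given by an almost extremal function for the $L^1$ inequality. The limiting random domain satisfies a mass transport identity, which forces $s\in I(D)$ almost surely.

The idea is borrowed from the theory of local limits of graphs and the mass transport principle \cite{BS,BLPS,AL}. It is also close to Furstenberg's use of random microsets \cite{Fu}. The reduction to $p=1$ is an argument of Cheeger--Buser type \cite{Bu}. The necessity proof adapts \cite{KZ,L08}. Theorem \ref{C} is in the spirit of the theorem of Bishop and Jones on uniformly wiggly continua \cite{BJ}.

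\section{Reduction to one parameter}

With $\delta=\delta_G$ and $\mu^s=\mu_G^s$, the $(p,\beta)$-Hardy inequality in $G$ reads
\begin{equation}\label{Hp}
\int|u|^p\,d\mu^s\le C_H\int(\delta|\nabla u|)^p\,d\mu^s,\qquad u\in\Lip_c(G).
\end{equation}
Define
\[
h_s(G)=\inf\Big\{\int\delta|\nabla u|\,d\mu^s:\ u\in\Lip_c(G),\ \int|u|\,d\mu^s=1\Big\}.
\]
This number is invariant under translations and dilations of $G$.

\begin{lemma}\label{indep}
Let $1\le p<\infty$ and $s\in\R$. Then \eqref{Hp} holds for some $C_H$ if and only if $h_s(G)>0$. In that case one may take $C_H=(p/h_s(G))^p$.
\end{lemma}

\begin{proof}
If $h_s(G)>0$, apply its definition to $|u|^p$ and use H\"older's inequality, as in \cite{Lsi,L14}.

Conversely, assume \eqref{Hp}. Take a locally finite Whitney cover of $G$ by balls $W_j=B(x_j,r_j)$, with $r_j=\delta(x_j)/20$, such that the balls $W_j^*=10W_j$ have bounded overlap. Take a nonnegative Lipschitz partition of unity $(\varphi_j)$, with $\varphi_j$ supported in $2W_j$ and $|\nabla\varphi_j|\le C/r_j$. If $2W_i$ meets $W_j$, then $r_i$ and $r_j$ are comparable and $W_i\subset W_j^*$. Put
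\[
\omega_j(f)=\frac1{|W_j^*|^2}\int_{W_j^*}\int_{W_j^*}|f(x)-f(y)|\,dx\,dy,
\qquad
\mathcal E(f)=\sum_jr_j^s\,\omega_j(f).
\]

Let $f=1_S$, where $S$ is measurable and has compact closure in $G$. Writing $f_W$ for the mean of $f$ over $W$, set $v=\sum_if_{W_i}\varphi_i\in\Lip_c(G)$. If $2W_i$ meets $W_j$, then $|f_{W_i}-f_{W_j^*}|\le C\omega_j(f)$. Consequently
\[
\delta|\nabla v|\le C\omega_j(f)\ \text{ a.e.\ on }W_j,
\qquad
\frac1{|W_j|}\int_{W_j}|v-f|\,dx\le C\omega_j(f).
\]
Since $\omega_j(f)\le1$ and $|v-f|\le1$, it follows that
\[
\int|v-f|^p\,d\mu^s+\int(\delta|\nabla v|)^p\,d\mu^s\le C\mathcal E(f).
\]
Applying \eqref{Hp} to $v$, we get
\[
\mu^s(S)\le2^p\int|f-v|^p\,d\mu^s+2^p\int v^p\,d\mu^s\le C(1+C_H)\,\mathcal E(1_S).
\]
Now let $u\in\Lip_c(G)$, take $S=\{|u|>\tau\}$, and integrate over $\tau>0$. This gives
\[
\int|u|\,d\mu^s\le C(1+C_H)\,\mathcal E(|u|).
\]
Finally, $\mathcal E(|u|)\le C\int\delta|\nabla u|\,d\mu^s$, by the $L^1$ Poincar\'e inequality on each $W_j^*$ and bounded overlap.
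\end{proof}

The next lemma is the usual perturbation of the weight; compare \cite{Lsi}.

\begin{lemma}\label{pert}
Let $h=h_s(G)>0$. Let $g:(0,\infty)\to(0,\infty)$ be locally Lipschitz, with $\tau|g'(\tau)|\le\frac h2g(\tau)$ for a.e.\ $\tau$. Then
\[
\int|u|\,g(\delta)\,d\mu^s\le\frac2h\int\delta|\nabla u|\,g(\delta)\,d\mu^s,\qquad u\in\Lip_c(G).
\]
In particular, $h_t(G)\ge h/2$ when $|t-s|\le h/2$.
\end{lemma}

\begin{proof}
We have $\delta|\nabla(u\,g(\delta))|\le\delta|\nabla u|g(\delta)+\frac h2|u|g(\delta)$ almost everywhere. Apply the definition of $h$ to $u\,g(\delta)$ and absorb the last term. For the final claim take $g(\tau)=\tau^{t-s}$.
\end{proof}

We record some elementary facts about limits. If $D$ is a component of $G$, then $\partial D\subset G^c$ and $\delta_D=\delta_G$ on $D$. If $G_k\to G$, then every compact subset of $G$ lies in $G_k$ for large $k$. Passing to the limit with a fixed test function therefore gives
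\begin{equation}\label{inherit}
h_s(D(G))\ge h_s(G)\ge h_s(\Omega)\qquad\text{for }G\in\Tan(\Omega).
\end{equation}
For the same reason, if $B$ is a ball, then any cover of $G^c\cap\overline B$ by open balls also covers $G_k^c\cap\overline B$ for large $k$. Hence
\begin{equation}\label{usc}
\Ha^\lambda_\infty(G^c\cap\overline B)\ge\limsup_{k\to\infty}\Ha^\lambda_\infty(G_k^c\cap\overline B).
\end{equation}
Finally, $(G,y)\mapsto G_y$ is continuous on $\{(G,y):y\in G\}$, and $(\Omega_x)_y=\Omega_{x+\delta_\Omega(x)y}$. Hence
\begin{equation}\label{tantan}
\Tan(G)\subset\Tan(\Omega)\qquad\text{for }G\in\Tan(\Omega).
\end{equation}

\section{Necessity}

\begin{prop}\label{nec}
If $h_s(G)>0$, then $s\notin I(G)$.
\end{prop}

\begin{proof}
Assume that $\mm(G)\le s$, so that in particular $s\ge0$. We must show that $\as(G)<s$ and that $G$ is wide. Put
\[
h=h_s(G),\qquad\varepsilon=\min\{h/2,1\},\qquad t=s-\varepsilon,\qquad q=n+1.
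\]
Note that $q+t-n\ge0$.

For $N\ge1$ let $g_N(\tau)=\min\{\tau^{-\varepsilon},N\tau^\varepsilon\}$ and $\nu_N=g_N(\delta)\mu^s$. Then $\nu_N\le N\mu^{s+\varepsilon}$, so $\nu_N$ is finite on bounded sets. Also, $\nu_N$ increases to $\mu^t$ as $N\to\infty$.

Let $\psi\in\Lip_c(\R^n)$, and for $\rho>0$ let $\eta_\rho=\min\{1,(\delta/\rho-1)_+\}$. Then $\psi\eta_\rho\in\Lip_c(G)$, and
\[
\int|\psi|\,\delta|\nabla\eta_\rho|\,d\nu_N\le2\int_{\{0<\delta\le2\rho\}}|\psi|\,d\nu_N\longrightarrow0\qquad(\rho\to0).
\]
So Lemma \ref{pert} gives
\[
\int|\psi|\,d\nu_N\le\frac2h\int\delta|\nabla\psi|\,d\nu_N\qquad\text{for all }\psi\in\Lip_c(\R^n).
\]
Take $\psi=\phi^q$ with $0\le\phi\in\Lip_c(\R^n)$ and use H\"older's inequality; all the integrals are finite. Then let $N\to\infty$. We obtain
\[
\int\phi^q\,d\mu^t\le(2q/h)^q\int(\delta|\nabla\phi|)^q\,d\mu^t.
\]
For $w\in G^c$ and $R>0$, choose $\phi(x)=\min\{1,(2-|x-w|/R)_+\}$. This gives
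\begin{equation}\label{growth}
\mu^t(B(w,R))\le C\int_{B(w,2R)\setminus B(w,R)}(\delta/R)^q\,d\mu^t\le C'R^t.
\end{equation}
The last step uses $q+t-n\ge0$ and the bound $\delta\le2R$ on $B(w,2R)$. Thus $\as(G)\le t<s$.

Suppose that $G$ is not wide. Fix $w\in G^c$ and put $V(R)=\mu^t(B(w,R))$. The supremum of $\delta/R$ over the annulus in \eqref{growth} tends to $0$ as $R\to\infty$. Hence $V(R)\le2^{-t-1}V(2R)$ for all large $R$. Iterating, we get
\[
V(R)\le2^{-k(t+1)}C'(2^kR)^t\longrightarrow0\qquad(k\to\infty).
\]
So $V(R)=0$ for all large $R$, which is impossible because $G\neq\emptyset$.
\end{proof}

\section{Mass transport and the proof of Theorem \ref{A}}

\begin{prop}\label{crit}
Let $s\in\R$, and let $\Omega_k$ be open sets with $h_s(\Omega_k)\to0$. Let $\mathcal T$ be the closure in $\K$ of $\{(\Omega_k)_x:k\ge1,\ x\in\Omega_k\}$. Then there is $G\in\mathcal T$ such that $D=D(G)$ has the following properties.
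\begin{enumerate}
\item[(a)] $\mm(D)\le s$.
\item[(b)] If $s<n$, then for every $R>0$,
\[
\liminf_{\tau\to0}\tau^{s-n}\big|\{y\in D\cap B_R:\delta_D(y)\le\tau\}\big|<\infty.
\]
\item[(c)] If $D$ is wide, then $\limsup_{R\to\infty}R^{-s}\mu_D^s(B_R)=\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a random limit.}
Choose nonnegative $u_k\in\Lip_c(\Omega_k)$ with
\begin{equation}\label{folner}
\int u_k\,d\mu^s_{\Omega_k}=1,\qquad\int\delta_{\Omega_k}|\nabla u_k|\,d\mu^s_{\Omega_k}\to0.
\end{equation}
Let $P_k$ be the image of the probability measure $u_k\mu^s_{\Omega_k}$ under the continuous map $x\mapsto(\Omega_k)_x$. After passing to a subsequence, $P_k$ converges weakly to a probability measure $P$ on $\K$, with $P(\mathcal T)=1$.

Let
\[
\mathcal R=\{(G,y)\in\K\times\R^n:\ y\in D(G)\}.
\]
Given $(G_0,y_0)\in\mathcal R$, cover a path from $0$ to $y_0$ in $G_0$ by small balls. This yields a connected finite union of balls $U$ containing $0$ and $y_0$, an open neighbourhood $\mathcal V$ of $G_0$, and a number $L\ge1$, such that
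\begin{equation}\label{box}
U\subset B_L,\qquad L^{-1}\le\delta_G\le L\ \text{ on $U$, for all }G\in\mathcal V.
\end{equation}
In particular $\mathcal V\times U\subset\mathcal R$. So $\mathcal R$ is open in $\K\times\R^n$, and is therefore locally compact and second countable. By Tonelli's theorem, the integrals over $D(G)$ below are Borel functions of $G$.

The map that exchanges the roles of $0$ and $y$,
\[
\iota(G,y)=\big(G_y,\,-y/\delta_G(y)\big),
\]
is a continuous involution of $\mathcal R$. If $\iota(G,y)=(G',y')$, then $\delta_{G'}(y')=1/\delta_G(y)$.

\smallskip
\emph{Step 2: the mass transport identity.}
We claim that, for every Borel function $f\ge0$ on $\mathcal R$,
\begin{equation}\label{MTP}
\int_\K\int_{D(G)}f(G,y)\,\delta_G(y)^{s-n}\,dy\,dP(G)
=\int_\K\int_{D(G)}f(\iota(G,y))\,\delta_G(y)^{-n}\,dy\,dP(G).
\end{equation}
Each side integrates $f$ against a locally finite Borel measure on $\mathcal R$, so it suffices to treat $f\in C_c(\mathcal R)$. By a partition of unity, we may assume that $f$ is supported in a set $\mathcal V\times U$ as in \eqref{box}. Extend $f$ by zero to $\K\times\R^n$.

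Let $\Phi(G)$ and $\Psi(G)$ be the inner integrals on the left and right of \eqref{MTP}. Both integrands belong to $C_c(\mathcal R)$, so $\Phi$ and $\Psi$ are continuous on $\K$. It is therefore enough to prove that $\int(\Phi-\Psi)\,dP_k\to0$.

Fix $k$, and write $\Omega=\Omega_k$, $u=u_k$ and $\delta=\delta_\Omega$. For $x,z\in\Omega$ put
\[
J(x,z)=f\Big(\Omega_x,\frac{z-x}{\delta(x)}\Big)\,\delta(x)^{-n}\,\delta(z)^{s-n}.
\]
This vanishes unless $x$ and $z$ lie in the same component of $\Omega$. In that case
\[
\iota\Big(\Omega_z,\frac{x-z}{\delta(z)}\Big)=\Big(\Omega_x,\frac{z-x}{\delta(x)}\Big).
\]
Substitute $y=(z-x)/\delta(x)$ in $\Phi(\Omega_x)$, and $y=(x-z)/\delta(z)$ in $\Psi(\Omega_z)$. We get
\[
\int\Phi\,dP_k=\iint u(x)J(x,z)\,dx\,dz,\qquad
\int\Psi\,dP_k=\iint u(z)J(x,z)\,dx\,dz.
\]
By \eqref{box}, with $C$ independent of $k$,
\begin{equation}\label{diff}
\Big|\int(\Phi-\Psi)\,dP_k\Big|\le C\int_{\{x\in\Omega:\,\Omega_x\in\mathcal V\}}\int_U|u(x+\delta(x)y)-u(x)|\,dy\ \delta(x)^{s-n}\,dx.
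\end{equation}

Every Lipschitz function $v$ satisfies
\[
\int_U|v(y)-v(0)|\,dy\le C_U\int_U|\nabla v(y)|\,|y|^{1-n}\,dy.
\]
Indeed, on a ball $B_r\subset U$ the standard potential estimate gives $|v(0)-v_{B_r}|\le C\int_{B_r}|\nabla v||y|^{1-n}\,dy$. Chaining the Poincar\'e inequality along the finitely many balls of $U$ gives $\int_U|v-v_{B_r}|\le C_U\int_U|\nabla v|$, and $|y|^{1-n}\ge L^{1-n}$ on $U$.

Apply this to $v(y)=u(x+\delta(x)y)$ and return to the variable $z=x+\delta(x)y$. By \eqref{box}, the pairs that occur satisfy $L^{-1}\le\delta(z)/\delta(x)\le L$ and $|x-z|<L^2\delta(z)$. So the right side of \eqref{diff} is at most
\[
C\int_\Omega|\nabla u(z)|\,\delta(z)^{s-n}\int_{B(z,L^2\delta(z))}|x-z|^{1-n}\,dx\,dz
\le C\int\delta|\nabla u|\,d\mu^s_\Omega.
\]
This tends to $0$ by \eqref{folner}, which proves \eqref{MTP}.

\smallskip
\emph{Step 3: small scales.}
Fix $R,\tau>0$. Let $f$ be the indicator of the set where $|y|<R$ and $\tau/2<\delta_G(y)\le\tau$. Then $f\circ\iota$ is the indicator of the set where $|y|<R\delta_G(y)$ and $1/\tau\le\delta_G(y)<2/\tau$. The inner integral on the right of \eqref{MTP} is thus at most $\tau^n|B_{2R/\tau}|=|B_{2R}|$. Hence
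\begin{equation}\label{layer}
\int\mu^s_{D(G)}\big(B_R\cap\{\tau/2<\delta_G\le\tau\}\big)\,dP(G)\le|B_{2R}|.
\end{equation}
We have $\delta_G\le R+1$ on $B_R$. Summing \eqref{layer} over dyadic layers therefore gives
\[
\int\mu^{s+\varepsilon}_{D(G)}(B_R)\,dP(G)<\infty\qquad\text{for every }\varepsilon>0.
\]
Using countably many $R$ and $\varepsilon$, we see that (a) holds for $P$-almost every $G$.

If $s<n$, summing \eqref{layer} over the layers below $\tau$ gives
\[
\int\tau^{s-n}\big|D(G)\cap B_R\cap\{\delta_G\le\tau\}\big|\,dP(G)\le\frac{|B_{2R}|}{1-2^{s-n}}.
\]
By Fatou's lemma along $\tau=2^{-j}$, property (b) holds for $P$-almost every $G$.

\smallskip
\emph{Step 4: large scales.}
For positive integers $R$ and $M$, let $f$ be the indicator of the set where $|y|<R$ and $\mu^s_{D(G)}(B_R)\le M$. The left side of \eqref{MTP} is at most $M$. With $D=D(G)$, the function $f(\iota(G,\cdot))$ is the indicator of
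\[
S_{R,M}=\big\{y\in D:\ |y|<R\delta_D(y),\ \ \mu_D^s\big(B(y,R\delta_D(y))\big)\le M\delta_D(y)^s\big\}.
\]
So, for $P$-almost every $G$,
\begin{equation}\label{fin}
\int_{S_{R,M}}\delta_D^{-n}\,dy<\infty\qquad\text{for all positive integers }R,M.
\end{equation}

We show that \eqref{fin} implies (c). Suppose that $D$ is wide and that $\mu^s_D(B_r)\le Ar^s$ for all large $r$. Choose $c>0$ and points $y_j$ with $|y_j|\to\infty$ and $c|y_j|\le\delta_D(y_j)\le2|y_j|$. After passing to a subsequence, the balls $W_j=B(y_j,\delta_D(y_j)/4)$ are pairwise disjoint.

Fix integers $R>2/c$ and $M\ge A(2R)^s$. For $y\in W_j$ we have $|y|\le\frac32|y_j|$ and $\delta_D(y)\ge\frac34c|y_j|$. Hence $|y|<R\delta_D(y)$, and so $B(y,R\delta_D(y))\subset B(0,2R\delta_D(y))$. It follows that $W_j\subset S_{R,M}$ for all large $j$. But $\int_{W_j}\delta_D^{-n}\,dy\ge5^{-n}|B_1|$ for each $j$, which contradicts \eqref{fin}.

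Thus $P$-almost every $G\in\mathcal T$ satisfies (a), (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{indep}, \eqref{H} is equivalent to $h_s(\Omega)>0$. If $h_s(\Omega)>0$, then \eqref{inherit} and Proposition \ref{nec} show that $s\notin I(D)$ for every limit domain $D$.

If $h_s(\Omega)=0$, apply Proposition \ref{crit} with $\Omega_k=\Omega$. This gives a limit domain $D$ with $\mm(D)\le s$. If $D$ is not wide, then $s\in I(D)$.

Suppose that $D$ is wide, and choose $w\in D^c$ with $|w|=1$. If $\as(D)<s$, then
\[
\mu_D^s(B_R)\le\mu^s_D(B(w,R+1))\le C(R+1)^s\qquad\text{for all }R>0,
\]
which contradicts (c). So $s\le\as(D)$, and again $s\in I(D)$.
\end{proof}

\section{Proof of Theorem \ref{B}}

We begin with four elementary facts about an open set $G$ and its complement $F=G^c$.

Suppose that $|F|=0$ and $0\le t\le n$. Let $B$ be a ball of radius $R$, and let $0<\tau<R$. Take a maximal family of disjoint balls of radius $\tau$ centred in $F\cap B$, and let $N$ be their number. The doubled balls cover $F\cap B$, and
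\[
N\tau^t\le C\tau^{t-n}\big|G\cap2B\cap\{\delta_G\le\tau\}\big|\le C\mu^t_G\big(2B\cap\{\delta_G\le\tau\}\big).
\]
This proves the first two facts.
\begin{enumerate}
\item[(F1)] If $|F|=0$, then $\dim_AF\le\as(G)$.

\item[(F2)] If $|F|=0$ and $0\le t\le n$, then
\[
\Ha^t(F\cap B)\le C\liminf_{\tau\to0}\tau^{t-n}\big|G\cap2B\cap\{\delta_G\le\tau\}\big|.
\]
In particular, $\Ha^t(F\cap B)=0$ if $\mu_G^t(2B)<\infty$.

\item[(F3)] If $\dim_AF<t$, then $\mu^t_G(B(w,R))\le CR^t$ for all $w\in F$ and $R>0$.

Indeed, choose $t'$ with $\dim_AF<t'<t$. For $j\ge0$, the part of $B(w,R)$ where $2^{-j-1}R<\delta_G\le2^{-j}R$ has volume at most $C2^{jt'}(2^{-j}R)^n$. Its $\mu_G^t$-measure is thus at most $C2^{-j(t-t')}R^t$. Now sum over $j$.

\item[(F4)] If $|F|=0$, $t<n$, and $\mu_G^t(B_R)\le CR^t$ for all large $R$, then $G$ is wide.

Indeed, the mean of $\delta_G^{t-n}$ over $B_R\setminus B_{R/2}$ is at most $C'R^{t-n}$. So $\delta_G\ge cR$ at some point of this annulus.
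\end{enumerate}

The next lemma explains why accessibility plays no role below dimension $n-1$.

\begin{lemma}\label{rays}
If $G\in\K$ and $\mm(D(G))<n-1$, then $D(G)=G$ and $|G^c|=0$.
\end{lemma}

\begin{proof}
Put $D=D(G)$. By assumption, $\int_{D\cap B_R}\delta_D^{-1}\,dy<\infty$ for all $R$. Suppose that the ray from $0$ in direction $\theta$ first leaves $D$ at distance $\rho<R$. Then $\delta_D(r\theta)\le\rho-r$ for $0<r<\rho$, so
\[
\int_0^\rho\delta_D(r\theta)^{-1}r^{n-1}\,dr=\infty.
\]
By polar coordinates, almost every ray from $0$ stays in $D$. Hence $|D^c|=0$. The set $G\setminus D$ is open and null, so it is empty.
\end{proof}

We say that $G$ satisfies $\mathrm{Cov}(s,A)$ if
\[
\mu_G^s\Big(B\setminus\bigcup_iB(x_i,2r_i)\Big)\le A\Big(R^s+\sum_ir_i^s\Big)
\]
for every ball $B$ of radius $R$ and every finite, possibly empty, cover of $G^c\cap\overline{2B}$ by balls $B(x_i,r_i)$. For $G=\Omega$ this is condition (iii).

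This condition is invariant under translations and dilations. It also passes to limits $G_k\to G$ with the same constant. Indeed, the compact set $\overline{2B}\setminus\bigcup_iB(x_i,r_i)\subset G$ lies in $G_k$ for large $k$, and $\delta_{G_k}^{s-n}\to\delta_G^{s-n}$ uniformly on it.

\begin{lemma}\label{cov}
Let $0\le s<n$. Suppose that $G$ satisfies $\mathrm{Cov}(s,A)$ and that $G^c$ has locally finite $\Ha^s$-measure. Then $\mu^s_G(B)\le AR^s$ for every ball $B$ of radius $R$.
\end{lemma}

\begin{proof}
Let $K=G^c\cap\overline{2B}$ and $\rho>0$. Cover $K$ by finitely many balls centred in $K$, with radii $r_i\le\rho$ and $\sum r_i^s\le C\Ha^s(K)+\rho$. The doubled balls lie in $\{\delta_G<2\rho\}$. Letting $\rho\to0$, we get
\begin{equation}\label{covH}
\mu^s_G(B)\le A\big(R^s+C\Ha^s(G^c\cap\overline{2B})\big).
\end{equation}
So $\mu_G^s$ is finite on every ball. Since $|G^c|=0$, (F2) gives $\Ha^s(G^c)=0$. Now apply \eqref{covH} again.
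\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{indep}, (i) is equivalent to $h_s(\Omega)>0$.

\smallskip
\emph{(i) implies (iii).} Put $q=n-s>1$. By Lemma \ref{indep} with exponent $q$,
\[
\int|u|^q\,d\mu^s_\Omega\le C\int_\Omega|\nabla u|^q\,dx,\qquad u\in\Lip_c(\Omega).
\]
Given $B=B(w,R)$ and a cover as in (iii), let
\[
u(x)=\min\Big\{1,\ \big(2-|x-w|/R\big)_+,\ \min_i\big(|x-x_i|/r_i-1\big)_+\Big\}.
\]
This function is supported in the compact set $\overline{2B}\setminus\bigcup_iB(x_i,r_i)\subset\Omega$. It equals $1$ on $B\setminus\bigcup_iB(x_i,2r_i)$, and $\int|\nabla u|^q\,dx\le C(R^s+\sum r_i^s)$. This proves (iii).

\smallskip
\emph{(i) implies (ii).} Let $G\in\Tan(\Omega)$, and suppose that $F=G^c$ has $\dim_HF\le s$. By \eqref{inherit}, $h_s(G)>0$. By Lemma \ref{pert}, $h_t(G)>0$ for all $t\in(s,n-1)$ close to $s$.

For such $t$, the implication just proved gives $\mathrm{Cov}(t,A_t)$ for $G$, with some $A_t$. Since $\Ha^t(F)=0$, Lemma \ref{cov} gives $\mm(G)\le t$. Hence $\mm(G)\le s$. Proposition \ref{nec} now gives $\as(G)<s$, and (F1) gives $\dim_AF<s$.

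\smallskip
\emph{The converse implications.} Suppose that $h_s(\Omega_k)\to0$, and take $G$ from Proposition \ref{crit}. By (a), we have $0\le\mm(D(G))\le s<n-1$. So Lemma \ref{rays} gives $D(G)=G$ and $|G^c|=0$. By (b) and (F2),
\begin{equation}\label{one}
G^c\text{ has locally finite $\Ha^s$-measure.}
\end{equation}
Moreover,
\begin{equation}\label{two}
\limsup_{R\to\infty}R^{-s}\mu^s_G(B_R)=\infty.
\end{equation}
Otherwise $G$ would be wide by (F4), and this would contradict (c).

If (i) fails, apply this with $\Omega_k=\Omega$. Then $G^c$ is a weak tangent of $\Omega^c$. It satisfies $\dim_HG^c\le s$ by \eqref{one}, and $\dim_AG^c\ge s$ by \eqref{two} and (F3). So (ii) fails. Thus (ii) implies (i).

Finally, suppose that $h_s(\Omega_k)\to0$ and that all the $\Omega_k$ satisfy $\mathrm{Cov}(s,A)$. Then $G$ satisfies $\mathrm{Cov}(s,A)$ too. By \eqref{one} and Lemma \ref{cov}, $\mu_G^s(B_R)\le AR^s$ for all $R$, contradicting \eqref{two}. So $h_s$ has a positive lower bound, depending only on $n,s,A$, on the class of open sets satisfying $\mathrm{Cov}(s,A)$. By Lemma \ref{indep}, (iii) implies (i), with the stated dependence of the constant.
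\end{proof}

\section{Proof of Theorem \ref{C}}

We use two classical facts.

\begin{itemize}
\item \emph{De Giorgi's theorem} \cite[Section 5.7]{EG}. If $D$ has locally finite perimeter, then its perimeter measure is $\Ha^{n-1}$ restricted to the reduced boundary $\partial^*D\subset\partial D$. At each $w\in\partial^*D$, the sets $(D-w)/r$ converge in $L^1_{\rm loc}$, as $r\to0$, to a half-space whose boundary contains $0$.

\item \emph{Tangents of continua.} Let $\Gamma\subset\R^2$ be a continuum with $0<\Ha^1(\Gamma)<\infty$. Then, for $\Ha^1$-almost every $w\in\Gamma$, the sets $(\Gamma-w)/r$ converge to a line in the local Hausdorff sense. Indeed, $\Gamma$ is rectifiable \cite[Section 3.2]{Fa}, so at almost every point the blow-ups of $\Ha^1|_\Gamma$ converge to length measure on a line \cite[Chapter 16]{Mat}. The bound $\Ha^1(\Gamma\cap B(z,r))\ge r$, valid for $z\in\Gamma$ and $r<\frac12\diam\Gamma$, upgrades this to convergence of sets.
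\end{itemize}

\emph{Step 1: reductions.}
Let $G=\lim G_k$, where $G_k=\Omega_{x_k}$.

In case (A), the set $G^c$ satisfies the same density condition as $\Omega^c$. Indeed, given $z\in G^c$, choose $z_k\in G_k^c$ with $z_k\to z$. Then $\limsup_k1_{G_k^c\cap B(z_k,r)}\le1_{G^c\cap\overline{B(z,r)}}$, and the reverse Fatou lemma applies.

In case (B), the set $G^c\cup\{\infty\}$ is a continuum in the Riemann sphere, since it is a Hausdorff limit of continua.

In both cases $\dim_HG^c\ge n-1$. By Theorem \ref{B}, \eqref{H} therefore holds for all $\beta<p-1$. Together with Lemmas \ref{indep} and \ref{pert}, this shows that the $(p,p-1)$-Hardy inequality implies the last assertion of Theorem \ref{C}.

A half-space has critical interval $\{n-1\}$. So, by Theorem \ref{A}, the $(p,p-1)$-Hardy inequality fails if some limit domain is a half-space. It remains to assume that $h_{n-1}(\Omega)=0$ and to find such a limit domain.

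Take $G\in\Tan(\Omega)$ and $D=D(G)$ from Proposition \ref{crit}, with $s=n-1$. The Lipschitz functions $v_\tau=\min\{1,\delta_D/\tau\}$ increase to $1_D$ as $\tau\downarrow0$. By (b),
\begin{equation}\label{BV}
\liminf_{\tau\to0}\int_{B_R}|\nabla v_\tau|\,dx<\infty\qquad\text{for every }R.
\end{equation}
Hence $D$ has locally finite perimeter. If $|D^c|>0$, then the perimeter is not zero, so $\Ha^{n-1}(\partial^*D)>0$.

For $w\in\partial D$ write $D^r=(D-w)/r$. It suffices to find $w$, an open half-space $H$ with $0\in\partial H$, and a sequence $r_j\to0$, such that
\begin{equation}\label{goal}
\delta_{D^{r_j}}\to\delta_H\quad\text{pointwise on }H.
\end{equation}
To see this, let $e$ be the inner unit normal of $H$, and put $y_j=w+r_je$. Then $y_j\in D$ for large $j$, and $\delta_G(y_j)/r_j\to1$. Any subsequential limit $G'$ of $G_{y_j}$ lies in $\Tan(\Omega)$, by \eqref{tantan}. It satisfies $\delta_{G'}=\delta_{H-e}$ on $H-e$, and by continuity on the closure of $H-e$. Thus $D(G')=H-e$.

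\smallskip
\emph{Step 2: case (A).}
Here $|D^c|>0$, so we can choose $w\in\partial^*D$. Let $H$ be the $L^1_{\rm loc}$ limit of $D^r$. Fix $x\in H$ and put $a=\delta_H(x)$.

We have $\limsup_{r\to0}\delta_{D^r}(x)\le a$. Otherwise, along a sequence $r\to0$, the sets $D^r$ would contain a fixed ball disjoint from $H$.

Now let $0<a'<a$. For small $r$, the ball $B(x,a')$ meets $D^r$. If it contained a point of $\partial D^r$, then the density condition for $G^c\supset\partial D$ would give
\[
|B(x,a)\setminus D^r|\ge c(a-a')^n.
\]
This is false for small $r$, because $B(x,a)\subset H$. Hence $B(x,a')\subset D^r$ for small $r$, and \eqref{goal} follows.

\smallskip
\emph{Step 3: case (B).}
Let $z\in\partial D$ and $0<\rho<1$. The circle $\partial B(z,\rho)$ meets $D$, because $D$ is connected, $0\in D$ and $|z|\ge1$. It also meets $D^c$, because $G^c\cup\{\infty\}$ is connected and contains $z$. So, for $0<r<1$,
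\[
\int_{B(z,r)}|\nabla v_\tau|\,dx\ge\int_0^r\max_{\partial B(z,\rho)}v_\tau\,d\rho\longrightarrow r\qquad(\tau\to0).
\]
By \eqref{BV}, at most $C_R/r$ disjoint discs of radius $r$ can be centred in $\partial D\cap B_R$. Hence $\partial D$ has locally finite length.

The domain $D$ is a component of the complement of a nondegenerate continuum in the sphere. Its spherical boundary is therefore a nondegenerate continuum. If $\partial D$ is bounded, it is itself a continuum. Otherwise $(\partial D\cap\overline{B_R})\cup\partial B_R$ is a continuum for every $R$. In either case $\Ha^1(\partial D)>0$, and for $\Ha^1$-almost every $w\in\partial D$ the sets $\partial D^r$ converge to a line $\ell$ through $0$.

Choose such a point $w$, taking it in $\partial^*D$ if $|D^c|>0$. Then $D$ has Lebesgue density $1/2$ or $1$ at $w$.

Fix a small $\kappa>0$. For small $r$, the set $\{x:|x|<1/\kappa,\ \dist(x,\ell)>\kappa\}$ misses $\partial D^r$. So each of its two components is either contained in $D^r$ or disjoint from it. By the density of $D$ at $w$, at least one of them is contained in $D^r$.

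Let $\kappa\to0$ and pass to a subsequence. We obtain $r_j\to0$ and a side $H$ of $\ell$ such that every compact subset of $H$ lies in $D^{r_j}$ for large $j$. Since $\partial D^{r_j}\to\ell$, \eqref{goal} follows. \qed

\section{Two applications}\label{s:app}

In the first application, the map is not assumed to extend to a homeomorphism of the ambient spaces, and the two ambient dimensions may differ.

\begin{coro}
Let $E\subsetneq\R^n$ and $E'\subsetneq\R^{n'}$ be nonempty closed sets, and let $g:E\to E'$ be a bi-Lipschitz bijection. Let $1\le p,p'<\infty$, and suppose that
\[
n-p+\beta=n'-p'+\beta'<\min\{n,n'\}-1.
\]
Then $\R^n\setminus E$ admits the $(p,\beta)$-Hardy inequality if and only if $\R^{n'}\setminus E'$ admits the $(p',\beta')$-Hardy inequality.
\end{coro}

\begin{proof}
Suppose that the first inequality fails. By Theorem \ref{B}, there are sets $F_k=(E-x_k)/r_k$ converging to a set $F$ with $\dim_HF\le s\le\dim_AF$. Extend $g$ to a Lipschitz map $\R^n\to\R^{n'}$, and put
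\[
g_k(y)=\frac{g(x_k+r_ky)-g(x_k)}{r_k}.
\]
Along a subsequence, $g_k\to g_\infty$ locally uniformly. The restrictions $g_k|_{F_k}$ are uniformly bi-Lipschitz. Hence $g_\infty|_F$ is bi-Lipschitz, and the sets $(E'-g(x_k))/r_k=g_k(F_k)$ converge to $F'=g_\infty(F)$.

Thus $\dim_HF'\le s\le\dim_AF'$. In particular there is a point $y\notin F'$, and $(F'-y)/\dist(y,F')$ is a weak tangent of $E'$. By Theorem \ref{B}, the second inequality fails. The converse follows by symmetry.
\end{proof}

In the second application, the complement may be thick at small scales and thin at large scales. The transition scale may vary arbitrarily from place to place.

\begin{coro}
Let $\Omega^c$ be the closure of $\bigcup_{z\in Z}K_z$, where $Z\subset\R^n$ and $z\in K_z$. Suppose that, for some $\lambda>0$ and $c>0$,
\[
\Ha^\lambda_\infty(K_z\cap B(w,r))\ge cr^\lambda\qquad\text{for all }z\in Z,\ w\in K_z,\ 0<r<\diam K_z.
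\]
Then $\Omega$ admits the $(p,\beta)$-Hardy inequality whenever $1\le p<\infty$ and
\[
\dim_AZ<n-p+\beta<\min\{\lambda,n-1\}.
\]
\end{coro}

\begin{proof}
Let $F=\lim T_k(\Omega^c)$ be a weak tangent, where the $T_k$ are similarities. For each $y\in F$, choose $z_k\in Z$ and $y_k\in T_k(K_{z_k})$ with $y_k\to y$.

If $\limsup_k\diam T_k(K_{z_k})>0$ for some $y$, then \eqref{usc} gives $\Ha_\infty^\lambda(F)>0$. So $\dim_HF\ge\lambda>s$.

Otherwise every $y\in F$ is the limit of the corresponding points $T_k(z_k)$. Approximating finite separated subsets of $F$ by subsets of $T_k(Z)$, we get $\dim_AF\le\dim_AZ<s$.

In both cases condition (ii) of Theorem \ref{B} holds for $F$.
\end{proof}

For instance, connected sets satisfy the hypothesis with $\lambda=1$. So if $Z$ contains one point from each component of $\Omega^c$, then \eqref{H} holds whenever $\dim_AZ<n-p+\beta<1$, whatever the shapes and sizes of the components.

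\end{document}
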